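# Reconstruction from a fully faithful functor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bondal and Orlov proved that a variety with ample canonical or anticanonical bundle is determined by its derived category. We replace the equivalence in their theorem by a fully faithful functor $D(M)\to D(X)$ between varieties of the same dimension. Such a functor always embeds the canonical ring of $M$ in that of $X$. If $K_M$ or $-K_X$ is big, it induces a birational map with $M\le_K X$. This answers the general type half of a question of Kawamata affirmatively. We show that the anticanonical half has a negative answer in dimension three.

## 1. Introduction

We work over an algebraically closed field $k$ of characteristic $0$. Varieties are smooth, projective and connected unless stated otherwise. We write $D(X)=D^b_{\rm coh}(X)$, and functors between these categories are exact and $k$-linear. For a divisor $A$, put $R(X,A)=\bigoplus_{r\ge0}H^0(X,rA)$.

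Let $f:M\dashrightarrow X$ be a birational map, resolved by $p:Y\to M$ and $q:Y\to X$. Following [Kaw17], we write $M\le_K X$ via $f$ if $q^*K_X-p^*K_M$ is linearly equivalent to an effective divisor.

### Previous results

Bondal and Orlov [BO95] gave a criterion for a functor $D(M)\to D(X)$ to be fully faithful. They showed that blow-ups and standard flips give such functors, and proposed that the minimal model program minimizes the derived category within a birational class. They also proved the reconstruction theorem: if $D(M)\simeq D(X)$ and $K_X$ or $-K_X$ is ample, then $M\cong X$.

Kawamata [Kaw02] weakened "ample" to "big", with the conclusion that $M$ and $X$ are $K$-equivalent. Equivalences also preserve the canonical and anticanonical rings [Orl03]. These results, and later extensions such as [IO26], require an equivalence, because an equivalence commutes with Serre functors.

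A fully faithful functor forces $\dim M\le\dim X$ [Ola23]. Kawamata asked what happens when the dimensions are equal.

> **Question** [Kaw17, Question 2.6]. Let $D(M)\to D(X)$ be fully faithful, with $\dim M=\dim X$. If $K_M$ or $-K_M$ is big, is $M\le_K X$?

The best previous result I know is due to Li, Lin and Zhao [LLZ24]: $M$ and $X$ are birational if $K_M$ is ample and $H^0(M,K_M)\ne0$. In the other direction, $M\le_KX$ need not give an embedding in dimension at least three [ZZ26].

### New results

In Theorems A, B and C, $\Phi:D(M)\to D(X)$ is fully faithful and $\dim M=\dim X=n\ge1$.

**Theorem A.** *Suppose that $K_M$ is big or that $-K_X$ is big. Then there are a birational map $f:M\dashrightarrow X$ and an integer $j$ such that $\Phi(\mathcal O_x)\cong\mathcal O_{f(x)}[j]$ for general $x\in M$. Moreover $M\le_K X$ via $f$.*

For example, a Fano $n$-fold whose derived category contains $D(\mathbb P^n)$ is rational. The next theorem needs no positivity assumption.

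**Theorem B.** *There are injective homomorphisms of graded algebras*
$$R(M,K_M)\hookrightarrow R(X,K_X),\qquad R(X,-K_X)\hookrightarrow R(M,-K_M).$$
*In particular $h^0(rK_M)\le h^0(rK_X)$ for all $r\geq 0$, and $\kappa(M)\le\kappa(X)$. There is also a variety $Y$ with surjective morphisms $p:Y\to M$ and $q:Y\to X$ such that $q^*K_X-p^*K_M$ is $\mathbb Q$-linearly equivalent to an effective divisor.*

**Theorem C.** *The functor $\Phi$ is an equivalence in each of the following cases.*

1. *$K_X$ is semiample and $M$ is birational to $X$.*
2. *$K_M$ is big and $K_X$ is nef. If one of them is ample, then also $M\cong X$.*
3. *$-K_X$ is semiample and $M\cong X$.*
4. *$X$ is Fano of Picard number one. In this case also $M\cong X$.*

Case 1 says that the derived category of a smooth good minimal model is minimal in its birational class, as Bondal and Orlov's proposal predicts.

In the anticanonical case of Theorem A, bigness is assumed on the target. It cannot be moved to the source.

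**Theorem D.** *There are a Fano threefold $M$ of Picard number one, a threefold $X$, and a fully faithful functor $D(M)\to D(X)$, such that $M\le_KX$ fails for every birational map.*

Theorems A and D together settle both halves of Kawamata's question. Section 7 adds that full faithfulness can be tested on skyscraper sheaves for an arbitrary exact functor, with no kernel given.

### Method

Comparing the two Serre functors gives a morphism $u:E\otimes\omega_M\to E\otimes\omega_X$ on the kernel $E$ of $\Phi$. It is not invertible in general. The main step is to show that it is *not nilpotent* on any product of dense open subsets of $M$ and $X$.

To prove this, we pair $u$ with a product of $n$ Kodaira–Spencer classes. Serre duality shows that the pairing is nonzero, while nilpotence would force it to vanish.

The vanishing is analogous to the isotropy of the global nilpotent cone [Lau88]. Products of degree one classes were used to detect dimension in [Ola23]. Passing to a component of the support of $E$ and taking determinants follows [Kaw02].

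## 2. A vanishing theorem for traces

Let $X$ be a variety of dimension $n$. Let $\mathbb K/k$ be a finitely generated field extension with transcendence basis $z_1,\dots,z_n$, and put $\partial_i=\partial/\partial z_i$.

### Kodaira–Spencer classes

Let $Y$ be any variety over $k$. Extend $\partial_i$ to an $\mathcal O_Y$-linear derivation of $\mathcal O_{Y_{\mathbb K}}$. For a quasi-coherent sheaf $F$ on $Y_{\mathbb K}$, let $J_iF$ be $F\oplus F$ with the module structure
$$a\cdot(b,c)=(ab,\ ac+\partial_i(a)b).$$
The functor $J_i$ is exact, and there is a functorial exact sequence
$$0\to F\to J_iF\to F\to0.\tag{2.1}$$
Applied termwise to complexes, it defines natural morphisms $\theta_{i,F}:F\to F[1]$ in $D(Y_{\mathbb K})$. Denote their Yoneda product by
$$\theta_F=\theta_{n,F}\cdots\theta_{1,F}:F\to F[n].$$

The sequence (2.1) commutes with flat pullback, with tensoring by a complex of vector bundles, and with forming the Čech complex of an affine cover, provided these data are defined over $k$. Hence every Fourier–Mukai functor $\Psi$ defined over $k$ satisfies
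$$\Psi_{\mathbb K}(\theta_F)=\pm\,\theta_{\Psi_{\mathbb K}F}.\tag{2.2}$$
This includes derived pushforwards along $k$-morphisms. Signs will play no role.

### The trace of a pair

Write $\omega=\omega_{X_{\mathbb K}/\mathbb K}$. A *pair* $(F,v)$ consists of an object $F\in D(X_{\mathbb K})$ and a morphism $v:F\to F\otimes\omega$. Its iterates are written $v^r:F\to F\otimes\omega^r$. Define
$$\tau(F,v)=\operatorname{tr}\bigl(v[n]\circ\theta_F\bigr)\in H^n(X_{\mathbb K},\omega)=\mathbb K .$$
We write $\tau(F)$ when $v$ is understood.

**Lemma 2.1.**

(a) *The function $\tau$ is additive on short exact sequences of coherent sheaves with compatible maps $v$.*

(b) *For every pair, $\tau(F,v)=\sum_i\pm\,\tau(\mathcal H^iF,\mathcal H^iv)$.*

*Proof.* We use additivity of traces in the filtered derived category [Ill71, Ch. V, §3.7]. It states that if $F$ is finitely filtered with perfect graded pieces, and $w:F\to F\otimes\omega[n]$ is a morphism in the filtered derived category, then
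$$\operatorname{tr}w=\sum_a\operatorname{tr}(\operatorname{gr}_aw).$$
Concretely, on a filtered locally free resolution, $w$ is represented by a block triangular Čech cocycle.

The morphism $\theta_{i,F}$ is represented by the roof
$$F\leftarrow\operatorname{Cone}(F\to J_iF)\to F[1],$$
which is functorial and exact in the complex $F$. So for any finite filtration of $F$, the morphism $\theta_F$ lifts to the filtered derived category, with graded pieces $\theta_{\operatorname{gr}_aF}$.

For (a), use the given two-step filtration. For (b), represent $v$ by a roof of bounded complexes and use the filtration by canonical truncations. Chain maps respect this filtration, and quasi-isomorphisms are filtered quasi-isomorphisms for it. ∎

**Theorem 2.2.** *Let $(F,v)$ be a pair, and let $U\subset X$ be a dense open subset defined over $k$. If $v$ is nilpotent on every sheaf $\mathcal H^i(F)|_{U_{\mathbb K}}$, then $\tau(F,v)=0$.*

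*Proof.* By Lemma 2.1(b), we may assume that $F$ is a sheaf. The subsheaves $\ker v^r$ stabilize to a subsheaf $N$. They filter $N$, and $v$ acts as zero on the graded pieces, so $\tau(N)=0$. The quotient $F/N$ is supported on $(X\setminus U)_{\mathbb K}$. It therefore suffices to prove the following claim.

*Claim. If $W\subsetneq X$ is closed, then $\tau(F,v)=0$ for every pair in which $F$ is a sheaf supported on $W_{\mathbb K}$.*

We use Noetherian induction on $W$. The empty case is trivial.

Suppose $W=W_1\cup W_2$ with $W_1,W_2$ proper closed subsets of $W$. The subsheaf of sections of $F$ supported on $(W_1)_{\mathbb K}$ is preserved by $v$, and the quotient is supported on $(W_2)_{\mathbb K}$. The claim follows from Lemma 2.1(a) and induction.

Now let $W$ be irreducible, with its reduced structure. The finite filtration $I_W^aF$ is preserved by $v$, so we may assume that $F$ is an $\mathcal O_{W_{\mathbb K}}$-module. Choose a projective resolution $W'\to W$ over $k$. It is an isomorphism outside a closed subset $W_0\subsetneq W$. Let $\rho:W'_{\mathbb K}\to X_{\mathbb K}$ be the induced map, and let $G=\rho^*F$ be the underived pullback. By the projection formula, $v$ makes $R\rho_*G$ into a pair.

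Since $W'_{\mathbb K}$ is smooth and projective of dimension less than $n$, we have $\operatorname{Ext}^n(G,G)=0$. Thus $\theta_G=0$, and $\theta_{R\rho_*G}=0$ by (2.2). Lemma 2.1(b) gives
$$0=\tau(R\rho_*G)=\sum_i\pm\,\tau(R^i\rho_*G).$$
For $i>0$, the sheaf $R^i\rho_*G$ is supported on $(W_0)_{\mathbb K}$, so its term vanishes by induction. Hence $\tau(\rho_*G)=0$.

The natural map $F\to\rho_*G$ is compatible with $v$. Its kernel and cokernel are supported on $(W_0)_{\mathbb K}$. By induction and additivity, $\tau(F)=\tau(\rho_*G)=0$. ∎

## 3. Comparing the Serre functors

In Sections 3–5, $\Phi:D(M)\to D(X)$ is fully faithful and $\dim M=\dim X=n$. By [Orl97] and [BV03], $\Phi$ has a kernel $E\in D(M\times X)$. We suppress pullbacks of line bundles and their sections to $M\times X$.

### The morphism $u$

We write convolution of kernels by juxtaposition, in the same order as composition of functors. Let $1_M,1_X$ be the structure sheaves of the diagonals, and put $T_M=\Delta_*\omega_M$ and $T_X=\Delta_*\omega_X$. The left and right adjoints of $\Phi$ have kernels
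$$\mathsf L=E^\vee\otimes\omega_X[n],\qquad \mathsf R=E^\vee\otimes\omega_M[n].$$
In particular $T_M\mathsf L\cong\mathsf RT_X$.

The units and counits
$$\eta:1_X\to E\mathsf L,\quad \varepsilon:\mathsf LE\to1_M,\quad \eta':1_M\to\mathsf RE,\quad \varepsilon':E\mathsf R\to1_X$$
exist as morphisms of kernels and satisfy the triangle identities [CW10]. Since $\Phi$ is fully faithful, the cones of $\varepsilon$ and $\eta'$ induce the zero functor. These cones are therefore zero, so $\varepsilon$ and $\eta'$ are isomorphisms.

Define
$$h:ET_M\mathsf L\cong E\mathsf RT_X\xrightarrow{\ \varepsilon'T_X\ }T_X,\qquad u=(hE)\circ(ET_M\varepsilon)^{-1}:ET_M\to T_XE.$$
By a triangle identity, $\mathsf R\varepsilon'$ is invertible. Hence
$$\mathsf Ru\ \text{ is an isomorphism.}\tag{3.1}$$

Put $\mathcal L=\omega_M^{-1}\boxtimes\omega_X$. We regard $u$ as a morphism $E\to E\otimes\mathcal L$, with iterates $u^r:E\to E\otimes\mathcal L^r$.

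**Lemma 3.1.** *Let $r\ge1$.*

(a) *For every $t\in H^0(X,-rK_X)$ there is $s\in H^0(M,-rK_M)$ with $t\,u^r=s\cdot\mathrm{id}_E$.*

(b) *For every $s\in H^0(M,rK_M)$ there is $t\in H^0(X,rK_X)$ with $s\,u^r=t\cdot\mathrm{id}_E$, such that multiplication by $t$ is zero on every $B\in D(X)$ with $\mathsf L(B)=0$.*

*Proof.* (a) By adjunction,
$$\operatorname{Hom}(E,ET_M^{-r})=\operatorname{Hom}(1_M,\mathsf RET_M^{-r})=\operatorname{Hom}(1_M,T_M^{-r})=H^0(M,-rK_M).$$
Under this bijection $s$ corresponds to $s\cdot\mathrm{id}_E$. Apply it to $t\,u^r$.

(b) View $s$ as a morphism $1_M\to T_M^r$, and put
$$g=(u^{r-1}T_M)\circ(Es):E\to T_X^{r-1}ET_M.$$
Define $t\in\operatorname{Hom}(1_X,T_X^r)=H^0(X,rK_X)$ as the composite
$$1_X\xrightarrow{\ \eta\ }E\mathsf L\xrightarrow{\ g\mathsf L\ }T_X^{r-1}ET_M\mathsf L\xrightarrow{\ T_X^{r-1}h\ }T_X^r .$$
It factors through $E\mathsf L$, so it acts as zero on $B$ whenever $\mathsf L(B)=0$.

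Now convolve with $E$ on the right. Use $hE=u\circ(ET_M\varepsilon)$, the interchange law, and a triangle identity:
$$tE=(T_X^{r-1}u)\circ g\circ(E\varepsilon)\circ(\eta E)=(T_X^{r-1}u)\circ g=s\,u^r.\qquad∎$$

### Non-nilpotence

Let $H=\bigoplus_i\mathcal H^i(E)$, and put
$$\overline H=H\Big/\bigcup_r\ker\bigl(u^r:H\to H\otimes\mathcal L^r\bigr).$$
The induced map $u:\overline H\to\overline H\otimes\mathcal L$ is injective.

**Theorem 3.2.** *Some irreducible component $Z$ of $\operatorname{Supp}\overline H$ surjects onto both $M$ and $X$.*

*Proof.* Take $\mathbb K=k(M)$ in Section 2, and let $\delta\in M_{\mathbb K}(\mathbb K)$ be the diagonal point. The restriction of $E$ to the generic fibre of $M\times X\to M$ is
$$P=\Phi_{\mathbb K}(\mathcal O_\delta)\in D(X_{\mathbb K}).$$
The isomorphism $\eta'$ survives base change, so $\Phi_{\mathbb K}$ is fully faithful. Thus
$$\operatorname{Ext}^*(P,P)=\operatorname{Ext}^*(\mathcal O_\delta,\mathcal O_\delta)=\textstyle\bigwedge^*\operatorname{Ext}^1(\mathcal O_\delta,\mathcal O_\delta).\tag{3.2}$$

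The functions $w_l=z_l\otimes1-1\otimes z_l$ are regular parameters at $\delta$. We have $\partial_iw_l=-1$ if $i=l$, and $\partial_iw_l=0$ otherwise. By the definition of $J_i$, the classes $\theta_{i,\mathcal O_\delta}$ therefore form a basis of the tangent space $\operatorname{Ext}^1(\mathcal O_\delta,\mathcal O_\delta)$. Their product is nonzero. By (2.2) and (3.2), $\theta_P$ spans the one-dimensional space $\operatorname{Ext}^n(P,P)$.

Trivialize $\omega_M$ at the generic point. Then $u$ restricts to a morphism $u_P:P\to P\otimes\omega$. By (3.1), $\mathsf R_{\mathbb K}(u_P)$ is an isomorphism with source $\mathcal O_\delta$, so $u_P\neq0$.

By Serre duality, the trace pairing
$$\operatorname{Ext}^n(P,P)\times\operatorname{Hom}(P,P\otimes\omega)\to\mathbb K$$
is perfect. Hence $\tau(P,u_P)\ne0$.

Suppose that no component of $\operatorname{Supp}\overline H$ surjects onto both factors. Then $\overline H$ vanishes on $V\times U$ for some dense open subsets $V\subset M$ and $U\subset X$. So $u_P$ is nilpotent on the cohomology sheaves of $P|_{U_{\mathbb K}}$. Theorem 2.2 gives $\tau(P,u_P)=0$, a contradiction. ∎

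We keep the notation $Z$, $\mathbb K$ and $P$. Let $\zeta$ be the generic point of $Z$.

### Proof of Theorem B

The module $\overline H_\zeta$ is nonzero and has finite length. After trivializing $\mathcal L$ at $\zeta$, the map $u$ acts injectively on it, hence bijectively. Since $Z$ surjects onto both factors, a nonzero section of a line bundle on $M$ or on $X$ is a unit at $\zeta$. It follows that in either of the relations
$$s\,u^r=t\cdot\mathrm{id}_E,\qquad t\,u^r=s\cdot\mathrm{id}_E,\tag{3.3}$$
we have $s=0$ if and only if $t=0$.

These relations are linear in $(s,t)$. So the sections supplied by Lemma 3.1 are unique, and they define injective linear maps
$$H^0(rK_M)\to H^0(rK_X),\qquad H^0(-rK_X)\to H^0(-rK_M).$$
Multiplication by a section commutes with $u$. Composing two relations of the same type therefore shows that these maps are multiplicative. This gives the two algebra embeddings.

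Let $Y\to Z$ be a projective resolution, with projections $p$ and $q$. Let $G$ be the pullback of $\overline H$ to $Y$, modulo torsion. Its rank $e$ is positive by Nakayama's lemma. The map $u:G\to G\otimes\mathcal L$ is generically surjective, hence generically invertible. The sheaf $G$ is locally free outside codimension two, so $\det u$ extends to a nonzero section of $\mathcal L^e|_Y$. Thus $e(q^*K_X-p^*K_M)$ is linearly equivalent to an effective divisor. ∎

## 4. Proof of Theorem A

We first record a standard fact. For a birational morphism $p:Y\to M$, let $K_{Y/M}$ be the ramification divisor. It is effective, and its components are exactly the $p$-exceptional prime divisors.

**Lemma 4.1.** *Let $p:Y\to M$ and $q:Y\to X$ be birational morphisms. Suppose $q^*K_X-p^*K_M\sim_{\mathbb Q}A$ with $A\ge0$. Then $A=K_{Y/M}-K_{Y/X}$. In particular $M\le_KX$, and every $q$-exceptional divisor is $p$-exceptional.*

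*Proof.* We have $A+K_{Y/X}\sim_{\mathbb Q}K_{Y/M}$, and both sides are effective. Every positive multiple of the exceptional divisor $K_{Y/M}$ has a one-dimensional space of sections. So the two sides are equal. ∎

By Kodaira's lemma, some power of a big line bundle has a nonzero section whose non-vanishing locus is affine. Also, $\operatorname{End}(P)=\mathbb K$ by (3.2), so $\operatorname{Supp}P$ is connected.

**Step 1: $P$ is supported at one closed point.**

Suppose first that $-K_X$ is big. Choose a nonzero $t\in H^0(-rK_X)$ such that $U=\{t\ne0\}$ is affine. Its image $s\in H^0(-rK_M)$ is nonzero, so $t\,u_P^r$ is an isomorphism by (3.3). Nakayama's lemma, applied to the cohomology sheaves of $P$, shows that $t$ vanishes nowhere on $\operatorname{Supp}P$. This support is therefore proper and contained in the affine scheme $U_{\mathbb K}$. It is finite and connected, hence a point.

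Suppose instead that $K_M$ is big. Choose a nonzero $s\in H^0(rK_M)$ such that $V=\{s\ne0\}$ is affine. Let $t\ne0$ be its image in $H^0(rK_X)$, and put
$$U=\{t\neq0\},\qquad S=\operatorname{Supp}E\cap(M\times U).$$
On $M\times U$, the map $s\,u^r$ is an isomorphism. Nakayama's lemma gives $S\subset V\times U$. So $S\to U$ is both proper and affine, hence finite, and $\dim S\le n$.

The generic fibre of $S\to M$ is thus finite. It is nonempty because $\zeta\in S$. This fibre is the open subset $\operatorname{Supp}P\cap U_{\mathbb K}$ of $\operatorname{Supp}P$. So the connected set $\operatorname{Supp}P$ has an isolated closed point, and it equals that point.

**Step 2: $P$ is a shifted skyscraper sheaf.**

This is the argument for point objects in [BO95]. Let $z$ be the support of $P$. Between any two nonzero finite length sheaves supported at $z$, there is a nonzero map factoring through the residue field $\kappa(z)$.

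Let $a\le b$ be the extreme degrees in which $P$ has cohomology. A nonzero map $\mathcal H^bP\to\mathcal H^aP$ gives a nonzero map $P\to P[a-b]$. By (3.2), $a=b$.

The sheaf $\mathcal H^aP$ has a nonzero endomorphism factoring through $\kappa(z)$. This endomorphism is invertible because $\operatorname{End}(P)=\mathbb K$. So $P\cong\kappa(z)[j]$ with $j=-a$, and $\kappa(z)=\mathbb K$.

**Step 3: the birational map.**

The point $z\in X(\mathbb K)$ defines a rational map $f:M\dashrightarrow X$. The isomorphism of Step 2 spreads out: over a dense open subset $V'\subset M$, the kernel $E$ is the structure sheaf of the graph of $f$, shifted by $j$. Hence $\Phi(\mathcal O_x)\cong\mathcal O_{f(x)}[j]$ for $x\in V'$.

Distinct skyscraper sheaves are orthogonal, so full faithfulness makes $f$ injective on $V'$. As the dimensions agree and the characteristic is zero, $f$ is birational.

The subvariety $Z\subset\operatorname{Supp}E$ dominates $M$, so it is the closure of the graph of $f$. The variety $Y$ in the proof of Theorem B therefore resolves $f$. Lemma 4.1 gives $M\le_KX$. ∎

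**Remark 4.2.** Theorems A and B recover the earlier reconstruction theorems. Suppose $\Phi$ is an equivalence and $K_X$ or $-K_X$ is big. Theorem B, applied to $\Phi$ and $\Phi^{-1}$, shows that the same holds for $M$. Theorem A then applies to both functors and gives $K_{Y/M}=K_{Y/X}$. This is Kawamata's theorem.

If $K_X$ or $-K_X$ is ample, it follows that $q$ contracts every curve contracted by $p$. So $f$ is a birational morphism without ramification, hence an isomorphism. This is the theorem of Bondal and Orlov.

## 5. Proof of Theorem C

**Proposition 5.1.** *The functor $\Phi$ is an equivalence if, for some $r\ge1$, one of the following holds:*

(a) *$|rK_X|$ is base point free and $h^0(rK_M)\ge h^0(rK_X)$;*

(b) *$|-rK_M|$ is base point free and $h^0(-rK_X)\ge h^0(-rK_M)$.*

*Proof.* (a) The injection $H^0(rK_M)\to H^0(rK_X)$ is bijective. By Lemma 3.1(b), every section of $rK_X$ annihilates every object $B$ with $\mathsf L(B)=0$. These sections have no common zero, so any such $B$ is zero. For every $F\in D(X)$, the cone of $F\to\Phi\mathsf L(F)$ is killed by $\mathsf L$. Hence this cone is zero, and $\Phi$ is essentially surjective.

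(b) The injection $H^0(-rK_X)\to H^0(-rK_M)$ is bijective. At any point of $M\times X$, we can therefore write $t\,u^r=s\cdot\mathrm{id}_E$ with $s$ a unit. Since $t$ commutes with $u$, the map $u$ is bijective on all stalks of $H$. So $u$ is an isomorphism.

The admissible subcategory $\Phi(D(M))$ is then invariant under the Serre functor of $X$. Its left and right orthogonals coincide, so it is an orthogonal direct summand of $D(X)$. Since $X$ is connected, $D(X)$ has no nontrivial such summand [Bri99, Example 3.2]. ∎

We now treat the four cases of Theorem C.

1. Plurigenera are birational invariants, so Proposition 5.1(a) applies.

2. By Theorem A, $X$ is birational to $M$. So $K_X$ is nef and big, hence semiample by the base point free theorem, and case 1 applies. The isomorphism in the ample case follows from Remark 4.2, applied to $\Phi$ or $\Phi^{-1}$.

3. Proposition 5.1(b) applies.

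4. By Theorem A and Lemma 4.1, $M$ and $X$ have a common resolution on which every $q$-exceptional divisor is $p$-exceptional. The number of remaining $p$-exceptional divisors is the Picard number of $X$ minus that of $M$. Since $X$ has Picard number one, there are none. So $f$ is an isomorphism in codimension one, and $M$ has Picard number one. It follows that $-K_M$ is big, hence ample. The map $f$ identifies the anticanonical rings, so $M\cong X$. Now apply case 3. ∎

## 6. Proof of Theorem D

Let $V$ be a $16$-dimensional half-spin representation of $\mathrm{Spin}_{10}$. Let $\Sigma_+\subset\mathbb P(V)$ and $\Sigma_-\subset\mathbb P(V^*)$ be the two spinor tenfolds. They are Fano of Picard number one and index $8$. For a subspace $\Lambda\subset V^*$, put
$$\Sigma_+(\Lambda)=\Sigma_+\cap\mathbb P(\Lambda^\perp),\qquad \Sigma_-(\Lambda)=\Sigma_-\cap\mathbb P(\Lambda).$$
Their expected dimensions are $10-\dim\Lambda$ and $\dim\Lambda-6$. We use two known results.

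**(I)** Let $\Lambda\subset V^*\otimes\mathcal O_B$ be a rank $8$ subbundle over a variety $B$, such that all the schemes $\Sigma_\pm(\Lambda_b)$ have dimension two. Then the total spaces of the two families $\Sigma_\pm(\Lambda_b)$ are derived equivalent.

Indeed, $\Sigma_+$ and $\Sigma_-$ are homologically projectively dual, with rectangular Lefschetz decompositions of length $8$ [Kuz06, §6.2]. Statement (I) is the main theorem of that theory for families of linear sections; see [Kuz07, §6], or [Per19] for a general base.

**(II)** For general $\Lambda$ of dimension $7$, the genus $7$ curve $\Sigma_-(\Lambda)$ is the moduli space of stable rank two bundles with $c_1=1$, $c_2=5$ on the threefold $\Sigma_+(\Lambda)$ [IM04]. In particular, the threefold determines the curve. A general curve of genus $7$ arises in this way [Muk95]. The same holds with the roles of $\Sigma_+$ and $\Sigma_-$ exchanged.

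### The embedding

Choose a general flag $\Lambda_7\subset\Lambda_9\subset V^*$, where subscripts denote dimensions. Put
$$C=\Sigma_+(\Lambda_9)\subset M=\Sigma_+(\Lambda_7),\qquad C'=\Sigma_-(\Lambda_7)\subset M'=\Sigma_-(\Lambda_9).$$
By the Bertini and Lefschetz theorems and adjunction, $C$ and $C'$ are smooth curves, and $M$ and $M'$ are Fano threefolds whose Picard groups are generated by the hyperplane class.

The $8$-dimensional subspaces between $\Lambda_7$ and $\Lambda_9$ form a projective line. They cut out a pencil of hyperplane sections of $M$ with base locus $C$, and a pencil of hyperplane sections of $M'$ with base locus $C'$. The total spaces of these pencils are $\mathrm{Bl}_CM$ and
$$X=\mathrm{Bl}_{C'}M'.$$
Pullback followed by the equivalence (I) gives a fully faithful functor
$$D(M)\hookrightarrow D(\mathrm{Bl}_CM)\simeq D(X).$$

### The threefolds $M$ and $M'$ are not isomorphic

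By (II), it suffices to show that $C\not\cong C'$. The assignments $\Lambda_7\mapsto[C']$ and $\Lambda_9\mapsto[C]$ are nonconstant rational maps to the moduli space of curves of genus $7$.

Suppose they agreed on the flag variety. Their common pullback to $\mathrm{GL}(V^*)$ would then be invariant under right translation by two distinct maximal parabolic subgroups. These subgroups generate the group, so the map would be constant. This is a contradiction. Hence $C\not\cong C'$ for a general flag.

### Failure of the inequality

Let $D_0\subset X$ be the exceptional divisor, and let $A$ be the pullback of the hyperplane class of $M'$. Then $F=A-D_0$ is the class of a fibre of $X\to\mathbb P^1$. The classes $A$ and $F$ are base point free and form a basis of $\operatorname{Pic}X$.

Let $G\ne D_0$ be a prime divisor, and write $G\sim aA+bF$. Intersecting with a general fibre of $D_0\to C'$ gives $b\ge0$. Intersecting with a curve that lies in a fibre of $X\to\mathbb P^1$ but not in $G$ gives $a\ge0$. So $|G|$ is base point free, and there is a nonconstant rational function on $X$ with poles only along $G$.

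Suppose now that $M\le_KX$ via some birational map. By Lemma 4.1, every prime divisor of $M$ is the transform of a prime divisor of $X$. If $X\dashrightarrow M$ contracted a prime divisor $G\ne D_0$, the function above would have no poles on $M$, which is impossible.

Some divisor must be contracted, because the Picard numbers of $X$ and $M$ differ. So exactly $D_0$ is contracted, and $M'\dashrightarrow M$ is an isomorphism in codimension one. It identifies the anticanonical rings of these two Fano varieties, so $M'\cong M$. This is a contradiction. ∎

## 7. The hypothesis in terms of skyscraper sheaves

The criterion of [BO95, Theorem 1.1] is stated for Fourier–Mukai functors, and not every exact functor is of that type [RVN19]. The following short argument, which may be known to experts, removes the restriction. Theorems A–C thus apply to any exact functor between varieties of equal dimension that satisfies the conditions below.

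**Proposition 7.1.** *Let $M$ and $X$ be varieties, with $m=\dim M$. An exact functor $\Psi:D(M)\to D(X)$ is fully faithful if and only if, for all closed points $x,y\in M$:*

- *$\operatorname{Hom}(\Psi\mathcal O_x,\Psi\mathcal O_x)=k$;*
- *$\operatorname{Hom}(\Psi\mathcal O_y,\Psi\mathcal O_x[i])=0$ unless $x=y$ and $0\le i\le m$.*

*Proof.* Necessity is clear. For sufficiency, note that $\Psi$ has left and right adjoints $\Psi^*$ and $\Psi^!$ by [BV03].

By the second condition, $A_x=\Psi^!\Psi\mathcal O_x$ is supported at $x$. Let $a\le b$ be the extreme degrees of its cohomology. Then $\operatorname{Hom}(\mathcal O_x,A_x[i])\neq0$ for $i=a$ and for $i=b+m$. So $a=b=0$, and $A_x$ is a sheaf.

For a coherent sheaf $G$ and $i<0$, we obtain
$$\operatorname{Hom}(\Psi^*\Psi G,\mathcal O_x[i])=\operatorname{Hom}(G,A_x[i])=0.$$
Hence $\Psi^*\Psi G$ has no cohomology in positive degrees. It follows that $\operatorname{Hom}(\Psi G,\Psi G'[i])=0$ for all coherent sheaves $G,G'$ and all $i<0$.

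An exact functor with this property is of Fourier–Mukai type [CS07, Theorem 1.1]. Now apply [BO95, Theorem 1.1]. ∎

## References

- [BO95] A. Bondal, D. Orlov, *Semiorthogonal decompositions for algebraic varieties*, arXiv:alg-geom/9506012.
- [Bri99] T. Bridgeland, *Equivalences of triangulated categories and Fourier–Mukai transforms*, Bull. London Math. Soc. 31 (1999).
- [BV03] A. Bondal, M. Van den Bergh, *Generators and representability of functors in commutative and noncommutative geometry*, Mosc. Math. J. 3 (2003).
- [CS07] A. Canonaco, P. Stellari, *Twisted Fourier–Mukai functors*, Adv. Math. 212 (2007).
- [CW10] A. Căldăraru, S. Willerton, *The Mukai pairing, I: a categorical approach*, New York J. Math. 16 (2010).
- [Ill71] L. Illusie, *Complexe cotangent et déformations I*, Lecture Notes in Math. 239, Springer, 1971.
- [IM04] A. Iliev, D. Markushevich, *Elliptic curves and rank-2 vector bundles on the prime Fano threefold of genus 7*, Adv. Geom. 4 (2004).
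- [IO26] D. Ito, N. Olander, *Bondal–Orlov reconstruction for tame stacks with trivial generic stabilizer*, arXiv:2609.28867.
- [Kaw02] Y. Kawamata, *D-equivalence and K-equivalence*, J. Differential Geom. 61 (2002).
- [Kaw17] Y. Kawamata, *Birational geometry and derived categories*, arXiv:1710.07370.
- [Kuz06] A. Kuznetsov, *Hyperplane sections and derived categories*, Izv. Math. 70 (2006).
- [Kuz07] A. Kuznetsov, *Homological projective duality*, Publ. Math. IHÉS 105 (2007).
- [Lau88] G. Laumon, *Un analogue global du cône nilpotent*, Duke Math. J. 57 (1988).
- [LLZ24] C. Li, X. Lin, X. Zhao, *Fully faithful functors, skyscraper sheaves, and birational equivalence*, arXiv:2402.12573.
- [Muk95] S. Mukai, *Curves and symmetric spaces, I*, Amer. J. Math. 117 (1995).
- [Ola23] N. Olander, *Ample line bundles and generation time*, J. Reine Angew. Math. 800 (2023).
- [Orl97] D. Orlov, *Equivalences of derived categories and K3 surfaces*, J. Math. Sci. 84 (1997).
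- [Orl03] D. Orlov, *Derived categories of coherent sheaves and equivalences between them*, Russian Math. Surveys 58 (2003).
- [Per19] A. Perry, *Noncommutative homological projective duality*, Adv. Math. 350 (2019).
- [RVN19] A. Rizzardo, M. Van den Bergh, A. Neeman, *An example of a non-Fourier–Mukai functor between derived categories of coherent sheaves*, Invent. Math. 216 (2019).
- [ZZ26] N. Zhang, S. Zhang, *Counterexamples to the inequality part of the DK conjecture in every dimension at least three*, arXiv:2612.01502.
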